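\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\diag}{diag}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\GG}{\mathcal G}
\newcommand{\g}{\mathfrak g}
\newcommand{\kk}{\mathfrak k}
\newcommand{\p}{\mathfrak p}
\newcommand{\z}{\mathfrak z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\n}{\mathfrak n}
\newcommand{\e}{\varepsilon}

\begin{document}
\title{How many lattices can have the same covolume?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\GG$ be an adjoint semi-simple Lie group without compact factors, other than $\PSL_2(\R)$ and $\PSL_2(\C)$. We prove that every irreducible lattice in $\GG$ has a presentation whose total length is at most linear in the covolume. The lattice may have torsion, and it need not be arithmetic or cocompact. This gives a quantitative form of Wang's finiteness theorem in its full generality: at most $v^{bv}$ such lattices have covolume at most $v$. For hyperbolic orbifolds of dimension at least four this rate is optimal, even among orbifolds of one volume.
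\end{abstract}

\maketitle

\section{Introduction}

Throughout, $\GG$ denotes a connected semi-simple real Lie group with trivial center and no compact factors, equipped with a Haar measure. We call $\GG$ \emph{exceptional} if it is isomorphic to $\PSL_2(\R)$ or $\PSL_2(\C)$. If $\GG$ is not exceptional, its irreducible lattices of covolume at most $v$ fall into finitely many conjugacy classes, by a theorem of Wang~\cite{Wang}. Emery~\cite{Emery} constructed arbitrarily large families of non-isomorphic lattices of equal covolume, and observed that Wang's theorem forces this covolume to grow with the family. Wang's proof does not tell how fast. Bounds have been found for torsion-free lattices and for arithmetic lattices. In this paper we prove a bound for all lattices.

It comes from a statement about each individual lattice. The \emph{length} of a finite presentation is the number of generators plus the sum of the lengths of the relators.

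\begin{theorem}\label{thm:pres}
Suppose that $\GG$ is not exceptional. There is a constant $C=C(\GG)$ such that every irreducible lattice of covolume $v$ in $\GG$ has a presentation of length at most $Cv$. If no simple factor of $\GG$ is exceptional, this holds for reducible lattices as well.
\end{theorem}

\begin{theorem}\label{thm:count}
Suppose that $\GG$ is not exceptional. There is a constant $b=b(\GG)$ such that, for $v\ge2$, the number of conjugacy classes of irreducible lattices of covolume at most $v$ in $\GG$ is at most $v^{bv}$. If no simple factor of $\GG$ is exceptional, the word ``irreducible'' can be omitted.
\end{theorem}

In particular, the covolume common to $m\ge3$ non-conjugate irreducible lattices is at least a constant times $\log m/\log\log m$. Both theorems fail for the two exceptional groups, as triangle groups and Dehn fillings show.

\medskip

For real hyperbolic spaces the bound has the right order of magnitude.

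\begin{cor}\label{cor:hyp}
Let $n\ge4$. There are constants $a,b>0$ such that, for large $v$, each of the following numbers lies between $v^{av}$ and $v^{bv}$:
\begin{enumerate}
\item the number of isometry classes of orientable hyperbolic $n$-orbifolds of volume at most $v$;
\item the largest number of these classes that have the same volume.
\end{enumerate}
\end{cor}

For manifolds this is the theorem of Burger, Gelander, Lubotzky and Mozes~\cite{BGLM}, and the lower bound is theirs. Gelander~\cite{Gel04} extended their upper bound, through short presentations, to torsion-free lattices in general $\GG$, leaving aside cocompact lattices in $\PSL_2(\R)^2$ and $\SL_3(\R)$. The work of Fr\k{a}czyk, Hurtado and Raimbault~\cite{FHR} on torsion-free arithmetic lattices covers these two groups.

Less was known in the presence of torsion. Passing to a torsion-free subgroup does not give the bounds above, because the necessary index is unbounded. Samet~\cite{Samet} bounded the Betti numbers linearly in the covolume, and Gelander~\cite{Gel11} did the same for the number of generators. Together with the enumeration of maximal arithmetic lattices, the latter result gives the bound of Theorem~\ref{thm:count} for \emph{arithmetic} lattices~\cite{BGLS,Gel11}. To our knowledge, no bound on the number of all lattices was available in $\SO(n,1)^\circ$ for $n\ge4$, or in $\PU(n,1)$ for $n\ge2$. These are the new cases of Theorem~\ref{thm:count}, while Theorem~\ref{thm:pres} extends~\cite{Gel11} from generators to relations for every non-exceptional $\GG$. We do not claim that Theorem~\ref{thm:count} is sharp for every group: in higher rank the congruence subgroup property leads to a much smaller bound~\cite{BL}.

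The proof makes no use of arithmeticity. We take from Gelander~\cite{Gel04,Gel11} the idea of retracting the complement of a union of totally geodesic submanifolds onto the thick part. Like Kazhdan and Margulis~\cite{KM}, we measure elements by the norm of their logarithm, so that torsion of small order creates no thin part. These norms are convex functions, as in the theory of Kempf and Ness~\cite{KN}, and this makes the retraction uniform. The main difficulty comes from the submanifolds of codimension two, which contribute relations of unbounded length. We show that the cost of each such relation is bounded by the volume of a region around the submanifold, and that these regions overlap boundedly.

\section{Norms on the Lie algebra}\label{sec:norms}

The letters $C$ and $c$ denote positive constants that depend only on $\GG$. They may change from line to line.

\subsection{}
Let $\g$ be the Lie algebra of $\GG$, with Killing form $\beta$, and let $X$ be the symmetric space of $\GG$. A point $x\in X$ determines a Cartan involution $\theta_x$, a decomposition $\g=\kk_x\oplus\p_x$, and a Euclidean norm given by $\|A\|_x^2=-\beta(A,\theta_xA)$. We use its restriction to $\p_x=T_xX$ as Riemannian metric. The path $s\mapsto\exp(sA)x$, $0\le s\le1$, then has length at most $\|A\|_x$.

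The adjoint of $\ad A$ is $-\ad\theta_xA$, so $\|A\|_x$ is the Hilbert--Schmidt norm of $\ad A$. Let $H\in\p_x$ be a unit vector, and write $A=\sum A_\lambda$ according to the eigenvalues $\lambda\in[-1,1]$ of $\ad H$. Then
\begin{equation}\label{eq:norm}
\|A\|^2_{\exp(tH)x}=\sum_\lambda e^{-2\lambda t}\|A_\lambda\|_x^2 .
\end{equation}
Hence, for $A\ne0$, the function $x\mapsto\|A\|_x$ is smooth and convex, and its logarithm is $1$-Lipschitz.

\subsection{}\label{ss:min}
Let $|A|^2$ be the sum of the squared moduli of the eigenvalues of $\ad A$. It is continuous in $A$. By Schur's inequality $\|A\|_x\ge|A|$, with equality exactly when $\ad A$ is normal, that is, when $[A,\theta_xA]=0$. We put
\[
\Min(A)=\{x\in X:\ \|A\|_x=|A|\}.
\]
Suppose that $Z=\Min(A)$ contains a point $z$. Then $A$ is semi-simple and its centralizer $\z(A)$ is $\theta_z$-stable. By~\eqref{eq:norm}, the function $\|A\|$ is constant along a geodesic ray from $z$ whose direction commutes with $A$. Along every other ray from $z$ it increases strictly to infinity. Thus $Z$ is a complete totally geodesic submanifold, with $T_zZ=\z(A)\cap\p_z$.

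Let $\pr\colon X\to Z$ be the nearest point projection. We have
\begin{equation}\label{eq:proj}
\|B\|_{\pr(x)}\le\|B\|_x\qquad(B\in\z(A),\ x\in X).
\end{equation}
Indeed, the derivative of $\|B\|^2$ at $z\in Z$ in the direction $H$ is $2\beta(H,[B,\theta_zB])$. Since $[B,\theta_zB]\in T_zZ$, it vanishes when $H$ is normal to $Z$, and~\eqref{eq:proj} follows by convexity.

\subsection{}
The elements of a nilpotent subalgebra can be almost minimized simultaneously, within a bounded distance.

\begin{lemma}\label{lem:nilp}
For each $\eta>0$ there is $D(\eta)>0$ with the following property. For every $x\in X$ and every nilpotent subalgebra $\n\subset\g$, there is $y\in X$ with $d(x,y)\le D(\eta)$ and
\[
\|B\|_y\le|B|+\eta\|B\|_x\qquad(B\in\n).
\]
\end{lemma}

\begin{proof}
By homogeneity we may fix $x$. The algebraic hull of $\n$ is nilpotent. It is therefore a sum $\mathfrak t\oplus\mathfrak u$, where $\mathfrak t$ is central and consists of semi-simple elements, and $\mathfrak u$ is a subalgebra of nilpotent elements. Some Cartan subalgebra contains $\mathfrak t$, and some Cartan involution $\theta_o$ preserves this Cartan subalgebra. Then $o\in\Min(S)$ for all $S\in\mathfrak t$.

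The centralizer of $\mathfrak t$ is reductive and $\theta_o$-stable, and $\mathfrak u$ lies in the nilradical of one of its minimal parabolic subalgebras. So there is $H\in\p_o$ commuting with $\mathfrak t$ such that $\mathfrak u$ lies in the sum of the positive eigenspaces of $\ad H$. By~\eqref{eq:norm}, $\|B\|_{\exp(tH)o}\to|B|$ as $t\to\infty$, uniformly on the unit sphere of $\n$.

Hence some $y$ satisfies the required inequality strictly on this sphere. The same $y$ works for all subalgebras of the same dimension close to $\n$. The nilpotent subalgebras of a given dimension form a compact subset of the Grassmannian, so finitely many points $y$ suffice.
\end{proof}

We choose $D(\eta)$ to be non-increasing in $\eta$.

\subsection{}\label{ss:codim}
From now on $\GG$ is not exceptional.

\begin{lemma}\label{lem:codim}
Let $A\in\g$ have a non-zero component in every simple factor, and suppose that $Z=\Min(A)$ is not empty. Then $Z$ has codimension at least two. If the codimension is two, one of the following holds.
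\begin{itemize}
\item[(E)] The group $\GG$ is simple and is not $\SL_3(\R)$, and $\exp(\R A)$ is the circle group of rotations about $Z$.
\item[(H)] Either $\GG=\PSL_2(\R)^2$ and both components of $A$ are hyperbolic, or $\GG=\SL_3(\R)$ and $A$ is conjugate to a multiple of $\diag(1,1,-2)$.
\end{itemize}
\end{lemma}

\begin{proof}
The codimension is a sum over the simple factors, so consider one factor. For $z\in Z$ write $A=A'+H$ with $A'\in\kk_z$ and $H\in\p_z$. These elements commute, and $\z(A)=\z(A')\cap\z(H)$.

If $H\ne0$, the codimension is at least the number of positive restricted roots that do not vanish on $H$, counted with multiplicity. This number is at least the real rank. In ranks one and two, inspection shows that it equals $1$ only for $\mathfrak{sl}_2(\R)$, and equals $2$ only for $\mathfrak{sl}_2(\C)$ and for singular $H$ in $\mathfrak{sl}_3(\R)$. In the last case, codimension two forces $A'=0$.

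If $H=0$, then $A$ acts on $\p_z$ as a non-zero skew-symmetric map, whose rank is the codimension. This rank is at least two, and if it is two then $A$ generates the rotations about $Z$. In $\mathfrak{sl}_3(\R)$ the rank is four. The lemma follows.
\end{proof}

Let $Z$ be of codimension two as in the lemma, and let $\fa$ be the span of all $A'$ with $\Min(A')=Z$. This is the line $\R A$, except in $\PSL_2(\R)^2$, where it is spanned by the two components of $A$. All these $A'$ have the same centralizer $\z$. The stabilizer of $Z$ in $\GG$ normalizes $\fa$, which is commutative and consists of semi-simple elements. Its Lie algebra is therefore $\z$.

The centralizers of semi-simple elements fall into finitely many conjugacy classes. Moreover $\z$ determines $Z$, and the transvections along $Z$ act transitively on it. So there are finitely many $\GG$-orbits of such pairs $(Z,z)$ with $z\in Z$, and any constant that depends only on the pair can be taken to depend only on $\GG$.

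\section{The thick part}\label{sec:thick}

In this section and the next, $\Gamma\subset\GG$ is an irreducible lattice. We normalize the Haar measure so that its covolume is $v=\vol(\Gamma\backslash X)$.

\subsection{}\label{ss:zass}
The theorem of Zassenhaus and Kazhdan--Margulis (see~\cite{KM} and~\cite[Theorem~8.16]{Rag}) provides $\e=\e(\GG)\in(0,1]$ such that, for every $x\in X$:
\begin{itemize}
\item[(Z)] the elements $A$ with $\exp A\in\Gamma$ and $\|A\|_x\le2\e$ generate a nilpotent subalgebra of $\g$.
\end{itemize}
Note that a semi-simple element of a nilpotent subalgebra is central in it. Put
\[
\Sigma=\{A\in\g:\ A\ne0,\ \exp A\in\Gamma,\ |A|\le\e/4\}.
\]
The exponential map is injective on $\{A:|A|\le\e/4\}$, so every bounded subset of $\g$ contains only finitely many elements of $\Sigma$. We define three closed $\Gamma$-invariant sets:
\begin{align*}
N&=\textstyle\bigcup_{A\in\Sigma}\Min(A),\\
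Y&=\{x\in X:\ \|A\|_x\ge\e\text{ for all }A\in\Sigma\},\\
Y'&=\{x\in X:\ \|A\|_x\ge\e/2\text{ for all }A\in\Sigma\}.
\end{align*}
The set $Y'$ contains the $(\log2)$-neighborhood of $Y$ and is disjoint from $N$.

Being irreducible, $\Gamma$ meets every proper connected normal subgroup of $\GG$ trivially~\cite[Ch.~V]{Rag}. So Lemma~\ref{lem:codim} applies to the elements of $\Sigma$, and $N$ is a locally finite union of submanifolds of codimension at least two. In particular $X\setminus N$ is non-empty and connected.

If $x\in Y'$, then $\Gamma$ meets the identity neighborhood $\exp\{A:\|A\|_x\le\e/4\}$ trivially. By compactness,
\begin{equation}\label{eq:bounded}
\#\{\gamma\in\Gamma:\ d(x,\gamma x)\le r\}\le C(r)\qquad(x\in Y'),
\end{equation}
where $C(r)$ depends only on $\GG$ and $r$. We fix $\delta=1/10$. By~\eqref{eq:bounded}, for every subgroup $\Lambda\subset\Gamma$:
\begin{itemize}
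\item[(V)] a ball of radius $\delta/2$ centered in $Y'$ has an image of volume at least $c$ in $\Lambda\backslash X$.
\end{itemize}

\subsection{}
The next lemma will be used both in $X=\Min(0)$ and in submanifolds of codimension two.

\begin{lemma}\label{lem:retract}
Let $Z=\Min(A)$ be non-empty, and let $\Sigma'\subset\Sigma\cap\z(A)$. Then
\[
Z^\circ=\{x\in Z:\ \|B\|_x>|B|\text{ for all }B\in\Sigma'\}
\]
deformation retracts onto
\[
Z^+=\{x\in Z:\ \|B\|_x\ge\e\text{ for all }B\in\Sigma'\}.
\]
A point $x$ with $\|B\|_x\ge\e/2$ for all $B\in\Sigma'$ is moved by at most $C$.
\end{lemma}

\begin{proof}
For $x\in Z$ let $u(x)$ be the minimum of $\e/4$ and the numbers $\|B\|_x-|B|$, $B\in\Sigma'$. This function is continuous, and $Z^\circ=\{u>0\}$. Let $S_x$ be the set of $B\in\Sigma'$ with $\|B\|_x\le\e$. We have $S_{x'}\subset S_x$ for $x'$ close to $x$.

Let $x\in Z^\circ$ with $S_x\neq\emptyset$, and write $u=u(x)$. By (Z) we may apply Lemma~\ref{lem:nilp} to the algebra generated by $S_x$, with $\eta=u/(2\e)$. By~\eqref{eq:proj} we may take the resulting point $y$ in $Z$. Then $\|B\|_y\le\|B\|_x-u/2$ for all $B\in S_x$. By convexity, the derivative of each of these functions at $x$, in the unit direction pointing away from $y$, is at least $u/(2D(\eta))$.

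Choose a continuous non-decreasing function $\kappa$ on $(0,\e/4]$, depending only on $\GG$, with $0<\kappa(u)<u/(2D(u/(2\e)))$. A partition of unity now gives a smooth vector field $W$ on $Z^\circ$, of norm at most one, such that
\[
W\|B\|>\kappa(u(x))\quad\text{at $x$, for all }B\in S_x.
\]
Along the forward trajectory of $x$ the function $u$ does not decrease, so the trajectory exists for all positive times. Each $\|B\|$ grows at a rate greater than $\kappa(u(x))$ until it reaches $\e$, and it can never cross the level $\e$ downwards. Hence the trajectory enters $Z^+$ at a time $t(x)\le\e/\kappa(u(x))$ and stays there. The crossings are transverse and locally finite in number, so $t(x)$ is continuous. Flowing until time $t(x)$ gives the deformation retraction. The points in the last assertion have $u(x)=\e/4$, which bounds $t(x)$.
\end{proof}

For $A=0$ and $\Sigma'=\Sigma$ we obtain a retraction
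\[
r\colon X\setminus N\to Y,
\]
which moves the points of $Y'$ by at most a constant $C_0$. In particular $Y$ is non-empty and path connected, and (V) gives $v\ge c$.

\subsection{}\label{ss:complex}
Choose $y_1,\dots,y_q\in Y$ whose images form a maximal $\delta$-separated subset of $\Gamma\backslash Y$, for the distance of $\Gamma\backslash X$. By (V) we have $q\le Cv$.

Consider the graph with vertex set $\Gamma\times\{1,\dots,q\}$, where the vertex $(\gamma,i)$ is \emph{located} at $\gamma y_i$. It has one edge for each ordered pair of distinct vertices whose locations are at distance at most $3\delta$. By~\eqref{eq:bounded} and the separation of the orbits, there is $L=L(\GG)\ge3$ such that at most $L$ vertices are located in any ball of radius $C_0+1$. We attach a $2$-cell along every based closed edge path of length at most $L$, and call the resulting complex $\widetilde K$.

The group $\Gamma$ acts freely on $\widetilde K$. The quotient $K$ has at most $Cv$ cells, and its $2$-cells have perimeter at most $L$.

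We say that an edge path with vertices $a_0,\dots,a_s$ \emph{traces} a path in $Y$ if the latter is a concatenation of $s+1$ arcs, the $i$-th of which lies in the open ball of radius $3\delta/2$ about the location of $a_i$. These balls cover $Y$. If two of them meet, the vertices are joined by an edge, and all bigons and triangles are filled in $\widetilde K$. So, as for the nerve of any open cover, $\widetilde K$ is connected and tracing defines a homomorphism $\pi_1(Y)\to\pi_1(\widetilde K)$.

\begin{lemma}\label{lem:onto}
The homomorphism $\pi_1(Y)\to\pi_1(\widetilde K)$ is surjective.
\end{lemma}

\begin{proof}
Consider an edge from $a$ to $a'$. The geodesic segment between their locations lies in $Y'$. Its image under $r$ is a path in $Y$ with the same endpoints, and it stays within $C_0+3\delta$ of the location of $a$. Trace this path by an edge path from $a$ to $a'$. Together with the given edge we get a closed path that visits at most $L$ distinct vertices. It decomposes into cycles of length at most $L$, so it is null-homotopic in $\widetilde K$. Replacing every edge of a loop in this way, we obtain a homotopic loop that traces a loop in $Y$.
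\end{proof}

\section{Meridians and volume}\label{sec:meridians}

\subsection{}\label{ss:strata}
Let $Z=\Min(A)$, with $A\in\Sigma$, have codimension two, and let $\fa$ and $\z$ be as in Section~\ref{ss:codim}. The set
\[
\Sigma_Z=\{B\in\Sigma:\ \Min(B)=Z\}\subset\fa
\]
is finite. We apply Lemma~\ref{lem:retract} with $\Sigma'=(\Sigma\cap\z)\setminus\Sigma_Z$. If $B\in\Sigma$ and $\Min(B)$ meets $Z$, then $B\in\z$ by (Z). Hence $Z^\circ$ consists of the points of $Z$ that lie on no other set $\Min(B)$ with $B\in\Sigma$. We call the components of the sets $Z^\circ$ the \emph{strata}.

The complement of the strata in $N$ is contained in a locally finite union of submanifolds of codimension at least three. As $X$ is simply connected, transversality shows that $\pi_1(X\setminus N)$ is normally generated by small circles around the strata, one for each stratum.

Choose one stratum $\Omega$ in each $\Gamma$-orbit. By Lemma~\ref{lem:retract} it contains a point $z\in Z^+$, which we fix. Put
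\[
h(x)=\min_{B\in\Sigma_Z}\|B\|_x .
\]
We claim that
\begin{equation}\label{eq:others}
\|B\|_x\ge\e\,e^{-d(\pr(x),z)}\qquad\text{if }h(x)\le2\e\text{ and }B\in\Sigma\setminus\Sigma_Z.
\end{equation}
For $B\in\z$ this follows from~\eqref{eq:proj} and the choice of $z$. For $B\notin\z$ we have $\|B\|_x>2\e$ by (Z).

Let $P=\pr^{-1}(z)$ be the normal plane to $Z$ at $z$. Along each ray from $z$ in $P$, the function $h$ increases strictly from $h(z)\le\e/4$ to infinity. So
\[
\sigma_\Omega=\{x\in P:\ h(x)=\e\}
\]
is a simple closed curve, which we call the \emph{meridian} of $\Omega$. By~\eqref{eq:others} it lies in $Y$, and the disc that it bounds in $P$ meets $N$ only at $z$. Therefore the $\Gamma$-translates of the meridians normally generate $\pi_1(X\setminus N)$. Applying $r$, we see that they normally generate $\pi_1(Y)$.

\subsection{}
With the chosen stratum $\Omega$ we associate the group $\Lambda_\Omega=\Gamma\cap\exp\fa$ and the region
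\[
R_\Omega=\{x\in X:\ d(\pr(x),z)<\delta,\ \ |\log(h(x)/\e)|<\delta\}.
\]
This region contains the open $\delta$-neighborhood of $\sigma_\Omega$, and it lies in $Y'$ by~\eqref{eq:others}. Let $v_\Omega$ be the volume of its image in $\Lambda_\Omega\backslash X$.

\begin{lemma}\label{lem:overlap}
We have $\sum_\Omega v_\Omega\le Cv$, the sum being over the chosen strata.
\end{lemma}

\begin{proof}
It suffices to show that the disjoint union of these images maps to $\Gamma\backslash X$ with fibers of size at most $C$. So we fix $x\in X$ and bound the number of pairs $(\Omega,\Lambda_\Omega\gamma)$ arising from elements $\gamma\in\Gamma$ with $\gamma x\in R_\Omega$.

If there is such a pair, then $x\in Y'$, and $\gamma^{-1}Z=\Min(B)$ for some $B\in\Sigma$ with $\|B\|_x\le2\e$. By~\eqref{eq:bounded} there are at most $C$ possibilities for $\gamma^{-1}Z$. The ball of radius $\delta$ about $z$ in $Z$ lies in $\Omega$. Hence $\gamma^{-1}\Omega$ is the stratum that contains the projection of $x$ to $\gamma^{-1}Z$. This leaves at most $C$ possibilities for $\gamma^{-1}\Omega$, and each of them determines $\Omega$.

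Fix one possibility, realized by $\gamma_0$. For any other $\gamma$ that realizes it, $\gamma\gamma_0^{-1}$ stabilizes $Z$ and moves $z$ by at most $2\delta$. The elements of $\GG$ with these two properties form a compact subset of a Lie group with Lie algebra $\z$. This set can be divided into at most $C$ pieces such that any two elements $g,g'$ of the same piece satisfy
\[
g'g^{-1}=\exp B,\qquad B\in\z,\quad\|B\|_z\le\e/4 .
\]
If $g,g'\in\Gamma$, then $B\in\Sigma\cup\{0\}$. Since $z\in Z^+$, this forces $B\in\Sigma_Z\cup\{0\}$, and so $g'g^{-1}\in\Lambda_\Omega$. Thus each piece accounts for at most one coset $\Lambda_\Omega\gamma$.
\end{proof}

\subsection{}
It remains to compare $v_\Omega$ with the size of the meridian. We treat the two cases of Lemma~\ref{lem:codim} in turn.

\begin{lemma}\label{lem:E}
In case {\rm(E)}, the group $\Lambda_\Omega$ is generated by a rotation $\rho$ of finite order $m\ge2$. The meridian is the concatenation of the $m$ translates of an arc of length at most $\e$ from a point $x$ to $\rho x$. Moreover, $\log m\le Cv_\Omega$.
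\end{lemma}

\begin{proof}
The group $\Lambda_\Omega$ is a non-trivial discrete subgroup of the circle $\exp\fa$. Let $A_0\in\fa$ be such that $\exp(sA_0)$ is the rotation of angle $2\pi s$, and take $\rho=\exp(A_0/m)$. The elements of $\Sigma_Z$ are integer multiples of $A_0/m$, so $A_0/m\in\Sigma_Z$ and $h(x)=\|A_0\|_x/m$. Hence $\sigma_\Omega$ is an orbit of the circle group, and its arc from $x$ to $\rho x$ has length at most $h(x)=\e$. Let $t$ be the distance from $z$ to $\sigma_\Omega$. Since $\e\le e^t\|A_0\|_z/m$, we have
\begin{equation}\label{eq:radius}
\log m\le t+C.
\end{equation}

There are unit vectors $U\in T_zZ$ and $H\in T_zP$ with $[U,H]\ne0$. Otherwise these two non-zero spaces would generate commuting ideals of the simple algebra $\g$. We fix $U$ and $H$ once for each $\GG$-orbit of pairs $(Z,z)$. Put $g=\exp(\delta U/2)$, and for a unit vector $H'\in T_zP$ consider
\[
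\varphi(s)=d\bigl(g\exp(sH)z,\ \exp(sH')z\bigr).
\]
This function is convex, and projecting to $Z$ gives $\varphi(s)\ge\varphi(0)$. If $\varphi(1)=\varphi(0)$, then $\varphi$ is constant on $[0,1]$ and the two geodesic segments span a flat rectangle. This would give $[U,H]=0$. Hence $\varphi(1)-\varphi(0)\ge c$, uniformly in $H'$ by compactness. By convexity, $\varphi(s)\ge cs$ for $s\ge1$.

Now take $x=\exp(tH)z\in\sigma_\Omega$, and consider the path $s\mapsto\exp(sU)x$ for $0\le s\le\delta/2$. Since $U$ commutes with $A_0$, we have $h=\e$ on this path, and its open $(\delta/2)$-neighborhood lies in $R_\Omega$. If $t\ge1$, its endpoint $gx$ is at distance at least $ct$ from every point of $\sigma_\Omega\supset\Lambda_\Omega x$. So, for any $t$, the image of the path in $\Lambda_\Omega\backslash X$ contains at least $c(1+t)$ points that are $\delta$-separated. By (V) we get $v_\Omega\ge c(1+t)$, and~\eqref{eq:radius} completes the proof.
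\end{proof}

\begin{lemma}\label{lem:H}
In case {\rm(H)}, the meridian is rectifiable, and its length $\ell$ satisfies $1+\ell\le Cv_\Omega$.
\end{lemma}

\begin{proof}
The reflection in $Z$ is an isometry of $X$. For $\PSL_2(\R)^2$ it is the product of the reflections in two geodesics, and for $\SL_3(\R)$ it is given by $\diag(-1,-1,1)$. Let $\tau$ be its composition with the geodesic symmetry at $z$. The fixed set of $\tau$ is $P$, which is therefore totally geodesic. As $\fa\subset T_zZ$, we have $\tau a\tau^{-1}=a^{-1}$ for $a\in\exp\fa$.

Suppose that $x,x'\in P$ and $a\in\exp\fa$ satisfy $d(x,ax')\le1$. Applying $\tau$ gives $d(x,a^{-1}x')\le1$, and so $d(x',a^2x')\le2$. The elements of $\GG\subset\mathrm{GL}(\g)$ that have positive real spectrum and move $x'$ by at most $2$ form a compact set. The principal square root is continuous on this set, and it sends $a^2$ to $a$. Hence $d(x',ax')\le C$, and $d(x,x')<C_1$ for a constant $C_1$. In other words, a $C_1$-separated subset of $P$ remains $1$-separated in $\Lambda_\Omega\backslash X$.

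For $\SL_3(\R)$, the plane $P$ is a hyperbolic plane. It is rotated by a subgroup $\SO(2)$ that centralizes $\fa$, so $\sigma_\Omega$ is a round circle. For $\PSL_2(\R)^2$, the plane $P$ is a product of two geodesics. In the corresponding Euclidean coordinates $(t_1,t_2)$, the function $h$ is strictly increasing in $|t_1|$ and in $|t_2|$, so $\sigma_\Omega$ consists of four monotone arcs. In both cases the part of $\sigma_\Omega$ in any ball of radius $C_1$ has length at most $C$. A maximal $C_1$-separated subset of $\sigma_\Omega$ thus has at least $c(1+\ell)$ points, and (V) gives the result.
\end{proof}

\section{Proof of Theorem~\ref{thm:pres}}

\subsection{}
Let $\Gamma$ be irreducible. The covering $\widetilde K\to K$ gives an exact sequence
\[
1\to\pi_1(\widetilde K)\to\pi_1(K)\to\Gamma\to1 .
\]
Collapsing a spanning tree of $K$ yields a presentation of $\pi_1(K)$ of length at most $Cv$. For each chosen stratum $\Omega$, let $w_\Omega$ be the word read along the projection to $K$ of an edge loop that traces $\sigma_\Omega$. By Lemma~\ref{lem:onto} and Section~\ref{ss:strata}, the words $w_\Omega$ generate $\pi_1(\widetilde K)$ as a normal subgroup of $\pi_1(K)$. We therefore obtain $\Gamma$ by imposing the relations $w_\Omega=1$.

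In case (H) we can choose $w_\Omega$ of length at most $C(1+\ell)$. This is at most $Cv_\Omega$ by Lemma~\ref{lem:H}.

In case (E), trace the arc of Lemma~\ref{lem:E} by an edge path of length at most $C$ from a vertex $a$ to $\rho a$. It projects to a loop in $K$, with word $w$, and we can take $w_\Omega=w^m$. Write $m=\sum_{i=0}^k e_i2^i$ with $e_i\in\{0,1\}$ and $k\le\log_2m$. We impose $w^m=1$ by adding generators $s_0,\dots,s_k$ and the relations
\[
s_0=w,\qquad s_{i+1}=s_i^2\quad(0\le i<k),\qquad s_0^{e_0}\cdots s_k^{e_k}=1 .
\]
This increases the length by at most $C\log m$, which is at most $Cv_\Omega$ by Lemma~\ref{lem:E}.

The resulting presentation of $\Gamma$ has length at most $Cv+C\sum_\Omega v_\Omega$. Lemma~\ref{lem:overlap} now proves the theorem for irreducible lattices.

\subsection{}
Suppose that no simple factor of $\GG$ is exceptional, and let $\Gamma$ be any lattice. There is a decomposition $\GG=\prod\GG_i$ such that the projection $\Gamma_i$ of $\Gamma$ to each $\GG_i$ is an irreducible lattice, and $\Gamma$ has finite index $j$ in $\prod\Gamma_i$ (see~\cite[Ch.~V]{Rag}). Only finitely many decompositions of $\GG$ exist. If $v_i$ is the covolume of $\Gamma_i$, then $v=j\prod v_i$ and $v_i\ge c$.

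Combine the presentations of the $\Gamma_i$, and add the commutators of generators from different factors. This presents $\prod\Gamma_i$ with length at most $C\prod v_i$. Passing to a $j$-sheeted cover of the presentation complex multiplies the length by at most $j$. So $\Gamma$ has a presentation of length at most $Cv$. \qed

\section{Proof of Theorem~\ref{thm:count}}

\subsection{}
A presentation of length at most $l$ is specified by its number of generators and by a string of at most $2l$ symbols, each of which is a generator, an inverse or a separator. So there are at most $(2l+2)^{2l+1}$ of them. By Theorem~\ref{thm:pres}, the lattices under consideration with covolume at most $v$ fall into at most $v^{Cv}$ isomorphism classes when $v\ge2$.

By the strong rigidity theorem of Mostow, Prasad and Margulis (see~\cite[Ch.~VII]{Mar}), an isomorphism between two of these lattices extends to an automorphism of $\GG$. Since $\GG$ has finite index in its automorphism group, each isomorphism class consists of at most $C$ conjugacy classes. This proves the theorem. \qed

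\subsection{}
The upper bound in Corollary~\ref{cor:hyp} is the case $\GG=\SO(n,1)^\circ$. For the lower bound we recall the argument of~\cite{BGLM}. By~\cite{GPS} and~\cite{Lub}, this group contains a torsion-free non-arithmetic lattice $\Delta$ that maps onto a free group of rank two. Hence $\Delta$ has at least $j!$ subgroups of index $j$, all of the same covolume.

By Margulis' criterion~\cite[Ch.~IX]{Mar}, the commensurator $\Delta^*$ of $\Delta$ in the full isometry group contains $\Delta$ with finite index. Two of our subgroups that define isometric manifolds are conjugate in $\Delta^*$, and each has at most $j\,[\Delta^*:\Delta]$ conjugates there. This leaves at least $(j-1)!/[\Delta^*:\Delta]$ pairwise non-isometric manifolds of volume $j\vol(\Delta\backslash X)$. Taking the largest $j$ for which this volume is at most $v$ proves the corollary. \qed

\begin{thebibliography}{99}

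\bibitem{BGLS} M.~Belolipetsky, T.~Gelander, A.~Lubotzky and A.~Shalev, \emph{Counting arithmetic lattices and surfaces}, Ann. of Math. (2) \textbf{172} (2010), 2197--2221.

\bibitem{BL} M.~Belolipetsky and A.~Lubotzky, \emph{Manifolds counting and class field towers}, Adv. Math. \textbf{229} (2012), 3123--3146.

\bibitem{BGLM} M.~Burger, T.~Gelander, A.~Lubotzky and S.~Mozes, \emph{Counting hyperbolic manifolds}, Geom. Funct. Anal. \textbf{12} (2002), 1161--1173.

\bibitem{Emery} V.~Emery, \emph{Arbitrarily large families of spaces of the same volume}, arXiv preprint, July 2011.

\bibitem{FHR} M.~Fr\k{a}czyk, S.~Hurtado and J.~Raimbault, \emph{Topological complexity of arithmetic locally symmetric spaces}, arXiv:2202.13940.

\bibitem{Gel04} T.~Gelander, \emph{Homotopy type and volume of locally symmetric manifolds}, Duke Math. J. \textbf{124} (2004), 459--515.

\bibitem{Gel11} T.~Gelander, \emph{Volume versus rank of lattices}, J. Reine Angew. Math. \textbf{661} (2011), 237--248.

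\bibitem{GPS} M.~Gromov and I.~Piatetski-Shapiro, \emph{Non-arithmetic groups in Lobachevsky spaces}, Publ. Math. IH\'ES \textbf{66} (1988), 93--103.

\bibitem{KM} D.~Kazhdan and G.~Margulis, \emph{A proof of Selberg's hypothesis}, Mat. Sb. \textbf{75} (1968), 163--168.

\bibitem{KN} G.~Kempf and L.~Ness, \emph{The length of vectors in representation spaces}, Algebraic geometry (Copenhagen, 1978), Lecture Notes in Math. 732, Springer, 1979, 233--243.

\bibitem{Lub} A.~Lubotzky, \emph{Free quotients and the first Betti number of some hyperbolic manifolds}, Transform. Groups \textbf{1} (1996), 71--82.

\bibitem{Mar} G.~Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem{Rag} M.~S. Raghunathan, \emph{Discrete subgroups of Lie groups}, Springer, 1972.

\bibitem{Samet} I.~Samet, \emph{Betti numbers of finite volume orbifolds}, Geom. Topol. \textbf{17} (2013), 1113--1147.

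\bibitem{Wang} H.-C. Wang, \emph{Topics on totally discontinuous groups}, Symmetric spaces, Dekker, 1972, 459--487.

\end{thebibliography}

\end{document}
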